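\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\sleg}[2]{\big(\frac{#1}{#2}\big)}

\begin{document}

\title[Fourier series in BMO and squares in progressions]{Fourier series in BMO and Rudin's conjecture on squares in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Rudin's conjecture that $N$ consecutive terms of an arithmetic progression contain $O(\sqrt N)$ squares, and we show that for large $N$ no progression contains more squares than $24j+1$. As a consequence, the series $\sum n^{-1}e^{2\pi i n^2x}$ and its analogues for all arithmetic progressions form a bounded subset of $\BMO$.
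\end{abstract}

\maketitle

\section{Introduction}

Whether a Fourier series with nonnegative coefficients has bounded mean oscillation is decided by a condition due to C.~Fefferman. Write $e(x)=e^{2\pi ix}$, let $\|\cdot\|_*$ be the $\BMO$ seminorm on the circle and, for $a_j\ge 0$, put
\begin{equation}\label{feff}
 \|a\|^2=\sup_{M\in\Z^+}\sum_{i=1}^\infty\Big(\sum_{iM\le j<(i+1)M}a_j\Big)^2.
\end{equation}
Then $\|a\|$ is comparable both to $\|\sum a_je(jx)\|_*$ and to the best constant in the Hardy inequality $\sum a_j|\widehat f(j)|\le C\|f\|_{H^1}$ (see \cite{SlSt}). Chamizo, C\'ordoba and Ubis \cite{CCU} analyzed the example $F(x)=\sum n^{-1}e(n^2x)$ and pointed to the open questions that appear for such frequencies when $L^p$ takes the place of $\BMO$. The best known of them is Rudin's problem \cite{rudin} of deciding whether the squares are a $\Lambda(p)$ set for $p<4$.

A $\Lambda(p)$ inequality passes, with the same constant, to the trace of the set on any arithmetic progression. One can ask if the $\BMO$ estimate for $F$ has the same stability, that is, if the series
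\begin{equation}\label{family}
 F_{q,r}(x)=\sum_{\substack{j\ge 1\\ qj+r\text{ is a square}}}\frac{e(jx)}{\sqrt j}
 \qquad (q\in\Z^+,\ r\in\Z)
\end{equation}
are bounded in $\BMO$ uniformly in $q$ and $r$. Note that $F_{1,0}=F$. Let $Q(N;q,r)$ be the number of $0\le j<N$ for which $qj+r$ is a square, and let $Q(N)$ be its maximum over all integers $q\ne0$ and $r$. The term $i=1$, $M=N$ in \eqref{feff} shows that a positive answer implies
\begin{equation}\label{rudin}
 Q(N)=O\big(\sqrt N\big),
\end{equation}
and the converse is also easy. The estimate \eqref{rudin} is the conjecture on squares in progressions stated by Rudin in 1960 \cite[\S4.6]{rudin}. Its strong form predicts $Q(N)=Q(N;24,1)$ for $N\ge6$.

Szemer\'edi \cite{szemeredi} proved $Q(N)=o(N)$, as Erd\H os had conjectured. By counting rational points on curves, Bombieri, Granville and Pintz \cite{BGP} obtained $Q(N)\le N^{2/3+o(1)}$ and Bombieri and Zannier \cite{BZ} reached $N^{3/5+o(1)}$, which is the best unconditional bound in the literature. Recently Kravatskiy \cite{kravatskiy} has deduced \eqref{rudin} from the $abc$ conjecture. Gonz\'alez-Jim\'enez and Xarles \cite{GJX} checked the strong form for $6\le N\le 52$ and added to it a conjecture on the uniqueness of the extremal progression. On the analytic side, Demeter \cite{demeter} has found the order of the $\Lambda(4)$ constant of the first $N$ squares, but the resulting bound for $Q(N;q,r)$ grows with $q$ and $r$. The survey \cite{CG} describes many related problems.

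\medskip

Here we prove \eqref{rudin} unconditionally, together with the strong form and the uniqueness conjecture for all large $N$. These results are stated in \S\ref{s_squares}, their consequences for \eqref{family} in \S\ref{s_bmo}, and the proofs are collected in \S\ref{s_proofs}. The $\Lambda(p)$ problem itself is not settled by our arguments.

Modulo a prime $p\nmid q$, the indices of the squares avoid a translate of the quadratic residues or of the nonresidues, and this suggests a sieve. There are two obstacles. The first is that all the useful primes could divide $q$. We exclude this by attaching to seven squares of the progression an abelian variety whose bad primes do not depend on $q$ or $r$. If almost all the primes in a suitable range divided $q$, it would be isogenous to the variety attached to a constant progression, and then $q$ would be small. The general strategy goes back to Parshin and Faltings \cite{faltings}, and Lemma~\ref{l_faltings} is a version of the Faltings--Serre method. In a related problem, Bennett and Siksek \cite{BeSi} exploited the primes dividing the common difference by means of Frey curves.

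The second obstacle is that a sieve bound loses a factor even when many primes are available. We therefore need an inverse theorem, saying that a set which nearly saturates the sieve has a large part in the image of a quadratic polynomial. For arbitrary sets of residues this is the inverse large sieve problem, on which partial results are given in \cite{GrHa}, \cite{hanson} and \cite{CMPY}. We treat translates of the quadratic residues, starting from Heath-Brown's square sieve \cite{HB}. We do not claim the plan of this step (amplification, Poisson summation, and Weyl's inequality to locate a common rational center) as new. To the best of our recollection, an argument of this kind is used in the preprint \cite{openai} on Ostmann's problem. We have not been able to consult its text and we assume nothing from it.

\section{Bounds for the number of squares}\label{s_squares}

The integers $j$ for which $24j+1$ is a square are the generalized pentagonal numbers $0,1,2,5,7,12,\dots$ Our main result is the following.

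\begin{theorem}\label{main}
 There exists $N_0$ such that for every $N\ge N_0$
 \[
  Q(N)=Q(N;24,1)=\sqrt{\frac{8N}{3}}+O(1).
 \]
 If in addition $N-1$ is a generalized pentagonal number, then $(24,1)$ is the only pair $(q,r)$ with $q>0$ and $\gcd(q,r)$ squarefree such that $Q(N;q,r)=Q(N)$.
\end{theorem}

In particular \eqref{rudin} holds. The proof uses Siegel's theorem and does not provide a value for $N_0$.

Theorem~\ref{main} comes from a bound that is sensitive to the common difference. Let $\varrho(q)$ be the number of solutions of $x^2\equiv1\pmod q$.

\begin{theorem}\label{uniform}
 Given $0<\theta<1$, for $N$ large enough in terms of $\theta$ and any coprime integers $q>0$ and $r$,
 \[
  Q(N;q,r)\le \varrho(q)\sqrt{\frac Nq}+\sqrt N\exp\big(-(\log N)^\theta\big).
 \]
\end{theorem}

Since $\varrho(q)=q^{o(1)}$, a progression with $\gcd(q,r)=1$ and more than $\varepsilon\sqrt N$ squares has $q$ bounded in terms of $\varepsilon$ when $N$ is large.

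\medskip

The next two propositions deal with the two obstacles mentioned in the introduction. We write a point of $\mathbb P^1(\Q)$ as $\tau=(q:r)$ with $q$ and $r$ coprime integers, and we put $\ell_\tau(X)=qX+r$ and $H(\tau)=\max(|q|,|r|)$. The notation $(q:r)\equiv(q':r')\pmod p$ means $p\mid qr'-q'r$. We call $\tau$ \emph{admissible} for $S\subset\Z$ if $\ell_\tau(j)\ell_\tau(j')$ is a nonzero square for all $j,j'\in S$. The point $\infty=(0:1)$, which represents the constant progression, is admissible for every set, and $\tau\equiv\infty\pmod p$ exactly when $p\mid q$.

\begin{proposition}\label{separation}
 There are absolute constants $c_0,C_0>0$ such that the following holds for any $\delta>0$ and $N$ large in terms of $\delta$. Let $S\subset[0,N)\cap\Z$ with $|S|\ge N^{1/4}$, and let $\tau,\tau_1,\tau_2$ be admissible for $S$, with
 \[
  H(\tau_1),H(\tau_2)\le N^2\qquad\text{and}\qquad H(\tau)>N^{C_0}.
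 \]
 If $\exp\big((\log N)^\delta\big)\le P\le N$, then at least $c_0P/\log P$ primes $p\in(P,2P]$ satisfy $\tau\not\equiv\tau_1$ and $\tau\not\equiv\tau_2\pmod p$.
\end{proposition}

In the inverse theorem the translations are arbitrary, and no relation between different primes is assumed.

\begin{proposition}\label{inverse}
 Given $0<\theta<1$ there exists $\delta>0$ such that the following holds for any $c,\varepsilon>0$ and $N$ large in terms of $\theta$, $c$ and $\varepsilon$. Let $\PP$ be a set of odd primes with at least $cP/\log P$ elements in $(P,2P]$ whenever $\exp\big((\log N)^\delta\big)\le P\le N$. Let $S\subset[0,N)\cap\Z$ with $|S|\ge\sqrt N\exp\big(-(\log N)^\theta\big)$, and assume that for each $p\in\PP$ there are $t_p\in\Z$ and $\epsilon_p=\pm1$ such that
 \[
  \epsilon_p\leg{j+t_p}{p}\ge0\qquad\text{for every }j\in S.
 \]
 Then there are coprime integers $1\le b\le N^\varepsilon$ and $|a|\le N^{1+\varepsilon}$ such that $(b:a)$ is admissible for a subset of $S$ with at least $N^{1/2-\varepsilon}$ elements.
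\end{proposition}

\section{A bounded family in BMO}\label{s_bmo}

We return to the series \eqref{family}. For a fixed $q$ they can be bounded in $\BMO$ by splitting the square roots into residue classes modulo $q$, but the number of classes enters the estimate. Theorem~\ref{main} removes this dependence.

\begin{theorem}\label{bmo}
 There is an absolute constant $C$ such that, for every $q\in\Z^+$ and $r\in\Z$, the set $\mathcal S=\{j\ge1: qj+r\text{ is a square}\}$ satisfies
 \[
  \sum_{j\in\mathcal S}\frac{|\widehat f(j)|}{\sqrt j}\le C\|f\|_{H^1}
  \qquad\text{and}\qquad
  \Big\|\sum_{j\in\mathcal S}b_je(jx)\Big\|_*\le C
 \]
 for all $f\in H^1$ and all $|b_j|\le j^{-1/2}$. In particular $\|F_{q,r}\|_*\le C$.
\end{theorem}

By \eqref{feff}, the exponent $1/2$ cannot be lowered even for $(q,r)=(1,0)$. By the John--Nirenberg inequality, the level sets of the oscillation of $F_{q,r}$ on any interval decay exponentially, with constants independent of the progression.

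\section{Proof of the results}\label{s_proofs}

Throughout, $N$ is large. The symbols $\ll$, $\asymp$, $O$ and $o$ are uniform in the sets and the progressions, and $\omega(n)$ is the number of prime factors of $n$. We first deduce the theorems from the two propositions.

\begin{proof}[Proof of Theorem~\ref{uniform}]
 Put $\tau=(q:r)$. The nonnegative square roots of the terms lie in an interval of length at most $\sqrt{qN}$ and in at most $\varrho(q)$ classes modulo $q$. Hence $Q(N;q,r)\le\varrho(q)(\sqrt{N/q}+1)$. This suffices if $H(\tau)\le N^{C_0}$, because then $\varrho(q)\le2^{\omega(q)+1}\le N^{1/4}$.

 Suppose that $H(\tau)>N^{C_0}$ and that the bound fails. Let $S$ be the set of $0\le j<N$ for which $qj+r$ is a nonzero square, so that $|S|\ge\sqrt N\exp(-(\log N)^{\theta'})$ with $\theta'=(1+\theta)/2$. Let $\PP$ be the set of odd primes not dividing $q$. By Proposition~\ref{separation} with $\tau_1=\tau_2=\infty$, it has the density required in Proposition~\ref{inverse}. We apply the latter with $qt_p\equiv r\pmod p$, $\epsilon_p=\sleg qp$ and $\varepsilon=1/50$. We get $\tau_1=(b:a)$, a squarefree integer $u$ and $S_1\subset S$ with $|S_1|\ge N^{0.48}$ such that
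 \[
  bj+a=uy_j^2\quad\text{with}\quad 1\le y_j\le N^{0.52}\qquad\text{for }j\in S_1.
 \]
 The $y_j$ are distinct and $b(qj+r)=quy_j^2+(br-aq)$.

 Now apply Proposition~\ref{separation} to $S_1$, with this $\tau_1$, with $\tau_2=\infty$ and with $P=N^{1/10}$. Only $O(1)$ primes in $(P,2P]$ divide $bu$, so there are $\gg P/\log P$ primes in this interval not dividing $buq(br-aq)$. For each of them $b(quy^2+br-aq)$ is a nonresidue for at least $(p-3)/2$ classes $y$, and the $y_j$ avoid those classes. The large sieve \cite[Th.7.14]{IK} gives
 \[
  |S_1|\ll (N^{0.52}+P^2)\frac{\log P}{P}\ll N^{0.42}\log N,
 \]
 a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
 Counting the integers coprime to $6$ up to $\sqrt{24N-23}$ gives $Q(N;24,1)=\sqrt{8N/3}+O(1)$. To bound $Q(N;q,r)$ we may reverse the progression and divide it by a square, so we assume that $q>0$ and that $g=\gcd(q,r)$ is squarefree.

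 The function $\varrho(q)/\sqrt q$ is multiplicative. At prime powers it exceeds $1$ only for $q=8$ and $q=3$, where it equals $\sqrt2$ and $2/\sqrt3$. Its maximum is therefore $\sqrt{8/3}$, attained at $q=24$, and its next largest value is $\sqrt{32/15}<3/2$, attained at $q=120$. By Theorem~\ref{uniform}, if $g=1$ and $q\ne24$ then $Q(N;q,r)\le\frac32\sqrt N$.

 If $g>1$ and $qj+r$ is a square, then $g$ divides $(qj+r)/g$. Hence $g$ is coprime to $q/g$ and $j$ lies in one class modulo $g$. The terms with $j$ in this class, divided by $g^2$, form a progression of length at most $\lceil N/2\rceil$ whose difference is coprime to its terms. Theorem~\ref{uniform} gives $Q(N;q,r)\le(\sqrt{4/3}+o(1))\sqrt N$.

 There remains the case $q=24$, $r=24a+1$, in which we count the generalized pentagonal numbers $g_0<g_1<\cdots$ lying in $[a,a+N-1]$. The gaps $g_i-g_{i-1}$ are $1,1,3,2,5,3,\dots$, namely $i$ for odd $i$ and $i/2$ for even $i$. For $n\ge2$ the numbers $\sigma_i=g_{i+n}-g_i$ thus satisfy $\sigma_{i+2}>\sigma_i$ and $\sigma_1-\sigma_0=g_{n+1}-g_n-1>0$. So $n+1$ of the $g_i$ span a length at least $g_n$, with equality only for $g_0,\dots,g_n$. This shows that $a=0$ is optimal, and that it is the only optimal value when $N-1=g_n$.
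\end{proof}

\begin{proof}[Proof of Theorem~\ref{bmo}]
 Let $a_j=j^{-1/2}$ for $j\in\mathcal S$ and $a_j=0$ otherwise. If $s_i$ is the number of elements of $\mathcal S$ in $[iM,(i+1)M)$, then $s_i\le Q(M)$ and $\sum_{I\le i<2I}s_i\le Q(IM)$. With $I$ running over the powers of two, the sum in \eqref{feff} is at most
 \[
  \sum_{i\ge1}\frac{s_i^2}{iM}\le\sum_I\frac{Q(M)Q(IM)}{IM}\ll\sum_I I^{-1/2}\ll1
 \]
 by \eqref{rudin}. This gives the Hardy inequality, and the second bound follows from it by the duality between $H^1$ and $\BMO$.
\end{proof}

\medskip

Both propositions use the fact that few Artin characters are biased on a given range of primes. Let $G_\Q$ be the absolute Galois group of $\Q$. For $B\ge2$, let $\XX_B$ be the set of irreducible complex characters $\chi$ of $G_\Q$ whose representation cuts out a field $K_\chi$ of degree a power of two and at most $B$. Let $D_\chi$ be the product of the primes ramified in $K_\chi$. We put $\chi(p)=\chi(\Fr_p)$ if $p\nmid D_\chi$ and $\chi(p)=0$ otherwise. Recall that the discriminant of $K_\chi$ is $(2D_\chi)^{O_B(1)}$. The following lemma is in the spirit of Linnik's theorem on least nonresidues and of \cite{DuKo}.

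\begin{lemma}\label{l_artin}
 There exists $C=C(B)$ with the following property. Let $X\ge2$, $P\ge C$, $0<\eta\le1$ and $k=\lceil C\log X/\log P\rceil$, and assume $2k\eta^{-2}\le P^{1/8}$. For any $|z_p|\le1$, the number $J$ of $\chi\in\XX_B$ with
 \[
  D_\chi\le X\qquad\text{and}\qquad\Big|\sum_{P<p\le2P}z_p\chi(p)\Big|\ge\eta P
 \]
 satisfies $J\le C(2k\eta^{-2})^k(k\log P)^B$.
\end{lemma}

\begin{proof}
 Implied constants depend on $B$. Let $\tilde\chi$ be the completely multiplicative function equal to $\chi(p)$ at the primes $p>4B^2$ and to $0$ at the other primes. Since $|\chi(p)|^2\le B$, for $Y\ge3$
 \[
  \sum_n|\tilde\chi(n)|^2e^{-n/Y}\ll Y\sum_n|\tilde\chi(n)|^2n^{-1-1/\log Y}\ll Y(\log Y)^B.
 \]
 Take $\chi\ne\chi'$ among the $J$ characters. Then $\chi\overline{\chi'}$ is a character of a $2$-group and has no trivial constituent. As $2$-groups are monomial, the Artin function $L(s,\chi\overline{\chi'})$ is a product of $O(1)$ Hecke $L$-functions of nontrivial characters, over fields of bounded degree, with discriminants and conductors $X^{O(1)}$. It is therefore entire and, by convexity, it is $\ll(X|2s|)^{O(1)}$ for $\Re s\ge3/4$. The series $\sum\tilde\chi(n)\overline{\tilde\chi'(n)}n^{-s}$ equals this function times an Euler product. In this half-plane the factors of the product are $1+O(p^{-3/2})$, apart from $O(\log X)$ factors which are $O(1)$. Mellin inversion gives
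 \[
  \sum_n\tilde\chi(n)\overline{\tilde\chi'(n)}e^{-n/Y}\ll Y^{3/4}X^{C_1}
 \]
 for some $C_1=C_1(B)$. By duality, summing over the $J$ characters,
 \[
  \sum_\chi\Big|\sum_{n\le Y}b_n\tilde\chi(n)\Big|^2\ll\big(Y(\log Y)^B+JY^{3/4}X^{C_1}\big)\sum_{n\le Y}|b_n|^2.
 \]
 Choose $Y=(2P)^k$ and choose $b_n$ so that the inner sum is $(\sum z_p\chi(p))^k$. Then $\sum|b_n|^2\le(kP)^k$ and
 \[
  J\ll(2k\eta^{-2})^k\big((k\log P)^B+JP^{-k/4}X^{C_1}\big).
 \]
 The second term contributes $O(JP^{-k/8}X^{C_1})=O(JX^{C_1-C/8})$, which is absorbed by the left-hand side if $C$ is large.
\end{proof}

For small $D_\chi$ we use the Siegel--Walfisz form of Chebotarev's theorem: for fixed $A$ and $B$, uniformly over the nontrivial $\chi\in\XX_B$,
\begin{equation}\label{siegel}
 \sum_{P<p\le2P}\chi(p)=o\Big(\frac{P}{\log P}\Big)\qquad\text{if }D_\chi\le(\log P)^A.
\end{equation}
This follows from \cite[Th.1.3]{LaOd} and Siegel's theorem, because an exceptional zero of the zeta function of $K_\chi$ is a zero of the zeta function of a quadratic subfield \cite[Th.3]{stark}.

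\begin{lemma}\label{l_faltings}
 Given $n$ and $d$ there exists $B$ with the following property. Let $\Gamma$ be a closed subgroup of $\GL_n(\Z_2)$, and let $f$ be a polynomial over $\Q_2$ of degree at most $d$ in the matrix entries which is not identically zero on $\Gamma$. Then $f$ has no zeros on some coset of an open normal subgroup of $\Gamma$ of index at most $B$.
\end{lemma}

\begin{proof}
 The functions $\Gamma\to\Z_2$ given by polynomials over $\Q_2$ of degree at most $d$ form a free $\Z_2$-module $W$ of rank bounded in terms of $n$ and $d$. The group $\Gamma$ acts continuously on $W$ by right translation. The kernel $\Gamma_0$ of its action on $W/2W$ is open, normal and of bounded index. After scaling we may assume that $f\in W$ and that $f(g)$ is a unit for some $g\in\Gamma$. Then $f(g\gamma)\equiv f(g)\pmod 2$ for every $\gamma\in\Gamma_0$.
\end{proof}

We now introduce the abelian varieties. Let $T$ be a set of seven integers in $[0,N)$ and put $\Delta_T=2\prod_{j<j'}(j'-j)$, where $j,j'\in T$. For $\tau=(q:r)$ admissible for $T$, consider the curve
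\[
 \mathcal C_\tau:\quad Y^4=(qX+rZ)\prod_{j\in T}(X-jZ),
\]
where $Y$ has weight $2$. It is a cyclic cover of $\mathbb P^1$ totally ramified over eight distinct rational points, so it has genus $9$. Its quotient $\mathcal C'_\tau$ by $Y\mapsto-Y$ has genus $3$. Let $A_\tau$ be the Prym variety of $\mathcal C_\tau\to\mathcal C'_\tau$. It has dimension $6$, and $\operatorname{Jac}\mathcal C_\tau$ is isogenous over $\Q$ to $\operatorname{Jac}\mathcal C'_\tau\times A_\tau$. Let $\rho_\tau:G_\Q\to\GL_{12}(\Z_2)$ be the representation on the $2$-adic Tate module of $A_\tau$.

\begin{lemma}\label{l_prym}
 Let $\tau$ and $\tau'$ be admissible for $T$.
 \begin{itemize}
  \item[(a)] The image of $\rho_\tau$ is a pro-$2$ group, and $\rho_\tau$ is unramified at every $p\nmid\Delta_T$.
  \item[(b)] If $\tau\equiv\tau'\pmod p$ and $p\nmid\Delta_T\prod_{j\in T}\ell_{\tau'}(j)$, then $\tr\rho_\tau(\Fr_p^4)=\tr\rho_{\tau'}(\Fr_p^4)$.
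  \item[(c)] If $A_\tau$ and $A_{\tau'}$ are isogenous over $\overline\Q$ and $H(\tau')\le N^4$, then $H(\tau)\le N^{C_2}$ for an absolute constant $C_2$.
 \end{itemize}
\end{lemma}

\begin{proof}
 (a) Let $\mathcal J=\operatorname{Jac}\mathcal C_\tau$ and let $\iota$ be the automorphism $Y\mapsto iY$. On $\mathcal J[2]$ we have $(1-\iota)^4=0$. The kernels of the powers of $1-\iota$ give a filtration whose quotients embed, compatibly with the Galois action over $\Q(i)$, in the subgroup of $\mathcal J$ fixed by $\iota$. By Hilbert's Theorem 90 a fixed class contains an invariant divisor. So this subgroup is generated by differences of ramification points, and these points are rational. Hence the Galois group of $\Q(i)$ acts unipotently on $\mathcal J[2]$, and the image of $\rho_\tau$ is pro-$2$.

 Let $p\nmid\Delta_T$. If $p$ divides no $\ell_\tau(j)$ with $j\in T$, then $\mathcal C_\tau$ has good reduction. Otherwise $p\nmid q$ and $p$ divides $\ell_\tau(j_1)$ for exactly one $j_1\in T$. By admissibility $\ell_\tau(j_1)=cp^{2s}$ with $p\nmid c$. With $Z=1$ and $\xi=X-j_1$ the curve is
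 \[
  Y^4=\xi(q\xi+cp^{2s})G(\xi),
 \]
 where $G$ has degree $6$, is separable modulo $p$, and $p\nmid G(0)$. Work over the completion of the maximal unramified extension of $\Z_p$. Take the model $\xi\xi'=p^{2s}$ of the projective line, which has two components, and normalize it in the function field of $\mathcal C_\tau$. Over the components we get the smooth curves with equations
 \[
  Y^4=q\xi^2G(\xi)\qquad\text{and}\qquad Y_1^4=G(0)\,\zeta(q\zeta+c),
 \]
 where $\xi=p^{2s}\zeta$ and $Y=p^sY_1$. Their genera are $7$ and $1$. In the completed local ring at the node, the right-hand side is $\xi^2$ times a unit, and the unit is a fourth power. So over the node the cover consists of two copies of the normalization of $Y^2=\xi$, which is the node $YY'=p^s$. Thus $\mathcal C_\tau$ has a semistable model whose special fibre consists of two smooth components meeting at two points. The same computation applies to $\mathcal C'_\tau$, with components of genera $2$ and $0$. Both Jacobians then have semistable reduction of toric rank $1$ \cite[\S9.2]{BLR}. Hence $A_\tau$ has good reduction and $\rho_\tau$ is unramified at $p$.

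 (b) The curves $\mathcal C_\tau$, $\mathcal C_{\tau'}$ and their quotients have good reduction at $p$. Modulo $p$ the right-hand sides of the two equations differ by a factor in $\F_p^*$, which is a fourth power in $\F_{p^4}$. So the reductions are isomorphic over $\F_{p^4}$, and the same holds for the quotients.

 (c) Sending three elements of $T$ to $0,1,\infty$, the branch points define a point $\mu(\tau)$ of the moduli space $M_{0,8}\subset\mathbb A^5$. Over $\overline\Q$, the variety $A_\tau$ is the fibre at $\mu(\tau)$ of a fixed abelian scheme $\mathcal A\to M_{0,8}$. Write $h$ for the logarithmic Weil height and $h_F$ for the stable Faltings height. We claim that
 \begin{equation}\label{heights}
  \max\big(1,h_F(\mathcal A_\mu)\big)\asymp1+h(\mu)\qquad\text{for }\mu\in M_{0,8}(\overline\Q).
 \end{equation}

 On a suitable finite \'etale cover $V\to M_{0,8}$, the scheme $\mathcal A$ is isogenous to a principally polarized abelian scheme with a theta structure. Its theta constants define a morphism $\Theta:V\to\mathbb P^m$, which is the classifying map followed by an immersion of the moduli space. The fibres of $\Theta$ are finite. Otherwise the Hodge structure of $\mathcal A$ would be locally constant along a curve, and so would be the line spanned by $dX/Y$, which is the $(1,0)$ part of an eigenspace of $\iota$. But the period map given by this line is \'etale \cite[Prop.3.9]{DeMo}, the eight weights being $1/4$.

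 For a morphism $\Theta$ with finite fibres from a quasi-projective variety one has $1+h(\Theta(v))\asymp1+h(v)$. Indeed, on a dense open subset the coordinates of $\Theta(v)$ are rational functions of those of $v$, and the latter are algebraic functions of the former, and one concludes by Noetherian induction. The same applies to $V\to M_{0,8}$. Finally, an isogeny of degree $n$ changes $h_F$ by at most $\frac12\log n$ \cite{faltings}, and the comparison between the theta height and the Faltings height \cite[Cor.1.3]{pazuki} gives
 \[
  \big|h(\Theta(v))-\tfrac12h_F(\mathcal A_v)\big|\ll\log\big(2+h(\Theta(v))\big).
 \]
 This proves \eqref{heights}.

 We have $h(\mu(\tau'))\ll\log N$, hence $\max(1,h_F(A_{\tau'}))\ll\log N$. We now use the isogeny theorem of Masser and W\"ustholz in the form \cite[Th.1.4]{GaRe}: two abelian varieties $A,A'$ over $\Q$ of given dimension that are isogenous over $\overline\Q$ are related by an isogeny of degree $\ll\max(1,h_F(A'))^{O(1)}$. It follows that $\max(1,h_F(A_\tau))\ll\log N$, and \eqref{heights} gives $h(\mu(\tau))\ll\log N$. The point $\tau$ is the image of a coordinate of $\mu(\tau)$ under a M\"obius map with integer coefficients of size $N^{O(1)}$, and (c) follows.
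\end{proof}

\begin{proof}[Proof of Proposition~\ref{separation}]
 Let $B$ be the constant of Lemma~\ref{l_faltings} for $n=36$ and $d=8$, and take $C_0=C_2+2$.

 We begin by making $S$ well distributed. Choose $0\le a<d\le N$ maximizing $d^{1/8}|S\cap(a+d\Z)|$. Replace $S$ by $\{j:a+dj\in S\}$, and replace each of the three linear forms $\ell(X)$ by $\ell(a+dX)$ divided by its content. Admissibility is preserved, and so are the congruences between the points modulo any $p\nmid d$. The heights change by a factor at most $2N$. So now $|S|\ge N^{1/8}$, $H(\tau_i)\le N^4$ and $H(\tau)>N^{C_2}$. For any $D\ge1$, a class modulo $D$ contains at most $D^{-1/8}|S|$ elements of $S$ if $dD\le N$, by maximality, and at most one element if $dD>N$.

 Take seven independent uniformly random elements of $S$. With probability $1-o(1)$ they are distinct and form a set $T$. If a squarefree $D$ divides $\Delta_T$, then one of the $21$ differences is divisible by a divisor of $D$ of size at least $(D/2)^{1/21}$. Therefore the probability that the elements are distinct and $D\mid\Delta_T$ is at most
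 \begin{equation}\label{prob}
  21\cdot2^{\omega(D)}(D/2)^{-1/168}\ll D^{-1/200}.
 \end{equation}

 Call a nontrivial $\chi\in\XX_B$ \emph{biased} if $D_\chi\le N^{22}$ and
 \[
  \Big|\sum_{P<p\le2P}\chi(p)\Big|\ge\frac{P}{2B\log P}.
 \]
 We apply Lemma~\ref{l_artin} with $2\le X\le2N^{22}$ and $\eta=(2B\log P)^{-1}$. Here $k\ll\log N\le(\log P)^{1/\delta}$. So, for some $C_3=C_3(\delta)$, the number of biased characters with $D_\chi\le X$ is at most
 \[
  (\log P)^{C_3k}\le(\log P)^{C_3}X^{1/400}.
 \]
 By \eqref{siegel}, every biased character has $D_\chi>(\log P)^{800C_3}$. Summing \eqref{prob} over dyadic ranges, the probability that $D_\chi\mid\Delta_T$ for some biased $\chi$ is $o(1)$. We fix a set $T$ for which this does not happen.

 \medskip

 Let $\Gamma\subset\GL_{36}(\Z_2)$ be the image of $\rho_\tau\oplus\rho_{\tau_1}\oplus\rho_{\tau_2}$. The class functions
 \[
  f_i(g)=\tr\rho_\tau(g^4)-\tr\rho_{\tau_i}(g^4),\qquad i=1,2,
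 \]
 are polynomials of degree $4$ on $\Gamma$. We claim that $f_1f_2$ is not identically zero. Otherwise it vanishes on the identity component $\mathbb G$ of the Zariski closure of $\Gamma$. Since $\mathbb G$ is irreducible, some $f_i$ vanishes on $\mathbb G$. The map $g\mapsto g^4$ is dominant on $\mathbb G$, because its differential at the identity is invertible. Hence $\tr\rho_\tau=\tr\rho_{\tau_i}$ on $\mathbb G$, and in particular on an open subgroup of $G_\Q$. By Faltings' semisimplicity and isogeny theorems \cite{faltings}, $A_\tau$ and $A_{\tau_i}$ are isogenous over a number field. This contradicts Lemma~\ref{l_prym}(c).

 By Lemma~\ref{l_faltings} and Lemma~\ref{l_prym}(a), there are a Galois extension $K/\Q$, unramified outside $\Delta_T$ and of degree a power of two at most $B$, and a conjugacy class $\mathcal K$ of $G=\operatorname{Gal}(K/\Q)$, such that $f_1f_2(\Fr_p)\ne0$ whenever $p\nmid\Delta_T$ and $\Fr_p\in\mathcal K$. The irreducible characters of $G$ belong to $\XX_B$ and satisfy $D_\chi\mid\Delta_T$, where $\Delta_T\le N^{22}$. So none of them is biased. The indicator function of $\mathcal K$ is $|\mathcal K||G|^{-1}\sum_\chi\overline{\chi(\mathcal K)}\chi$, and $\sum_\chi|\chi(\mathcal K)|\le B$. Hence the number of primes in $(P,2P]$ with $\Fr_p\in\mathcal K$ is at least
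 \[
  \frac1B\Big(\frac12+o(1)\Big)\frac{P}{\log P}-O(\log N).
 \]
 We discard the $O(\log N)$ primes dividing $d\Delta_T\prod_{j\in T}\ell_{\tau_1}(j)\ell_{\tau_2}(j)$. By Lemma~\ref{l_prym}(b), the remaining ones satisfy $\tau\not\equiv\tau_1$ and $\tau\not\equiv\tau_2$. The result follows with $c_0=1/(3B)$.
\end{proof}

\medskip

The proof of the inverse theorem uses two classical inequalities. The first is Weyl's, in the following form \cite[Lem.4.4]{GrTa}, where $\|\cdot\|$ is the distance to the nearest integer and $0<\eta<1/2$:
\begin{equation}\label{weyl}
 \Big|\sum_{1\le v\le V}e(\alpha v^2)\Big|\ge\eta V
 \ \Longrightarrow\
 \|b\alpha\|\le\frac{\eta^{-O(1)}}{V^2}\ \text{ for some }1\le b\le\eta^{-O(1)}.
\end{equation}
The second is Bonami's hypercontractive inequality \cite{bonami}. Applied to a multiplicative function with independent random signs at the primes, it says that for nonnegative $x_u$ indexed by squarefree integers
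\begin{equation}\label{bonami}
 \sum_{u_1\cdots u_{2k}\text{ is a square}}x_{u_1}\cdots x_{u_{2k}}\le\Big(\sum_ux_u^2(2k-1)^{\omega(u)}\Big)^k.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{inverse}]
 Take $\delta=\min\big(1/20,(1-\theta)/9\big)$, write $\lambda=\log N$ and put
 \begin{gather*}
  P_0=\exp(\lambda^\delta),\qquad P_1=\exp(\lambda^{1-6\delta}),\qquad P_2=\sqrt{NP_1},\\
  R=\lfloor\lambda^{1-8\delta}\rfloor,\qquad k=\lfloor\lambda^{3\delta}\rfloor.
 \end{gather*}
 With these choices
 \begin{equation}\label{param}
  |S|\ge2^{-o(R)}\sqrt N,\qquad P_1^{1/k}\lambda^{k^2}=2^{o(R)},\qquad P_1^k=N^{o(1)}.
 \end{equation}
 Let $\PP_i=\PP\cap(P_i,2P_i]$. Choose an integer $t$ with $t\equiv t_p\pmod p$ for all the primes in these three sets. For a product $m$ of distinct such primes put $\epsilon_m=\prod_{p\mid m}\epsilon_p$ and $\phi_m(j)=\epsilon_m\sleg{j+t}{m}$. Thus $\phi_p$ takes only the values $0$ and $1$ on $S$.

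 The value $0$ is rare. Let $n_p$ be the number of $j\in S$ with $p\mid j+t$. A nonzero difference of elements of $S$ has at most $\lambda$ prime factors in $\PP_i$, so $\sum_{p\in\PP_i}n_p(n_p-1)\le\lambda|S|^2$. Hence the mean of $n_p$ over $\PP_i$ is at most $1+|S|\sqrt{\lambda/|\PP_i|}\le|S|/\lambda^2$. Let $L$ be the product of the $R$ primes of $\PP_0$ with the smallest $n_p$. Note that
 \begin{equation}\label{sizeL}
  2^R=L^{o(1)}\qquad\text{and}\qquad L=P_1^{o(1)}.
 \end{equation}
 Define, for $i=1,2$,
 \[
  W=\prod_{p\mid L}(1+\phi_p)=\sum_{g\mid L}\phi_g,\qquad
  \Phi_i=\frac1{|\PP_i|}\sum_{p\in\PP_i}\phi_p,\qquad
  \Psi_i=\frac1{|\PP_i|^2}\sum_{\substack{p,p'\in\PP_i\\p\ne p'}}\phi_{pp'}.
 \]
 We have $0\le W\le2^R$ on $\Z$. For all but $o(|S|)$ elements $j\in S$ we have $W(j)=2^R$ and $\Phi_1(j),\Phi_2(j)\ge1/2$.

 Fix a Schwartz function $w\ge0$ with $w\ge1$ on $[0,1]$ whose Fourier transform $\psi$ is real, even and supported in $[-1,1]$. Poisson summation and the evaluation of Gauss sums give, for $m>1$,
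 \begin{equation}\label{poisson}
  \sum_{j\in\Z}w\Big(\frac jN\Big)\phi_m(j)
  =\frac{2N}{\sqrt m}\,\Re\Big[\epsilon_m\kappa_m\sum_{s\ge1}\leg sm e\Big(-\frac{st}m\Big)\psi\Big(\frac{sN}m\Big)\Big],
 \end{equation}
 where $\kappa_m=1$ or $i$ according as $m\equiv1$ or $3\pmod4$. In particular this sum is $O(\sqrt m)$. Since $\Phi_i^2\le|\PP_i|^{-1}+\Psi_i\le1$,
 \[
  \Phi_1^2\Phi_2^2\le\Psi_1\Psi_2+|\PP_1|^{-1}\Psi_2+|\PP_2|^{-1}.
 \]
 Multiply by $w(j/N)W(j)$ and sum over $j\in\Z$. The left-hand side gives $\gg2^R|S|$. The last two terms give $O(2^R\sqrt LP_2\lambda/P_1)$ and $O(2^RN\lambda/P_2)$, and both are $o(\sqrt N)$ by \eqref{sizeL}. Hence
 \begin{equation}\label{signal}
  \sum_{j\in\Z}w\Big(\frac jN\Big)W(j)\Psi_1(j)\Psi_2(j)\ge2^{(1-o(1))R}\sqrt N.
 \end{equation}

 \medskip

 Let $d$ and $n$ run over the products of two distinct primes of $\PP_1$ and of $\PP_2$ respectively, and let $\E$ denote the uniform average. We expand \eqref{signal} and apply \eqref{poisson} with $m=ndg$ and $g\mid L$. Only $s\le M:=P_1^4$ occur. Write $s=uv^2$ with $u$ squarefree. From now on $u$ is a positive squarefree integer unless otherwise stated. Since $v<P_2$, we have $\sleg sn=\sleg un$, and \eqref{signal} implies
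 \begin{equation}\label{signal2}
  \E_{n,d}\Big|\sum_{u\le M}\leg un\alpha_u\Big|\ge2^{(1-o(1))R},
 \end{equation}
 where
 \begin{equation}\label{alpha}
  \alpha_u=\sum_{g\mid L}\frac{\epsilon_g\kappa_{\nu g}}{\sqrt{yg}}\sum_{v\ge1}\leg{uv^2}{dg}e\Big(\frac{uv^2\beta}{g}\Big)\psi\Big(\frac{uv^2}{yg}\Big).
 \end{equation}
 The parameters are
 \[
  y=\frac{nd}N\in[P_1^3,16P_1^3],\qquad\beta\equiv-\frac t{nd}\pmod L,\qquad\nu\equiv nd\pmod4,
 \]
 with $\beta\in[0,L]$ and $\nu\in\{1,3\}$. For fixed $d$, the coefficients $\alpha_u$ depend on $n$ only through $(y,\beta,\nu)$.

 We show next that the terms with $u>L^2$ are negligible in \eqref{signal2}. Fix $d$, and regard $y,\beta,\nu$ as free parameters in the ranges above. Counting the terms in \eqref{alpha} gives
 \begin{equation}\label{trivial}
  \alpha_u\ll2^Ru^{-1/2}.
 \end{equation}
 We claim that, uniformly in the parameters,
 \begin{equation}\label{meansq}
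  \sum_{u>L^2}|\alpha_u|^2\ll\lambda^32^R.
 \end{equation}
 For $g,g'\mid L$ put $f=gg'/\gcd(g,g')^2$. The function $u\mapsto\sleg u{gg'}$ on $\Z$ has period at most $L$, and its normalized Fourier coefficients are at most $f^{-1/2}$ in modulus. So, for $U\ge L^2$ and any real $\xi$, the sum of $\sleg u{gg'}e(u\xi)$ over all the integers in a subinterval of $(U,2U]$ is
 \[
  \ll f^{-1/2}(U+L\log L)\ll f^{-1/2}U.
 \]
 Let $\alpha_{u,G,v}$ be the part of \eqref{alpha} with $G/2<g\le G$ and a given $v$. We remove the factor $\sleg{uv^2}d$, extend the sum to all integers $u$, and expand the square. The factors involving $\psi$ have bounded variation, so partial summation gives
 \[
  \sum_{U<u\le2U}|\alpha_{u,G,v}|^2\ll\frac U{yG}\sum_{g,g'\mid L}f^{-1/2}
  =\frac{2^RU}{yG}\prod_{p\mid L}(1+p^{-1/2})\ll\frac{2^RU}{yG}.
 \]
 Only $v\le\sqrt{yG/U}$ contribute, and there are $O(\lambda)$ dyadic values of $G$. By Minkowski's inequality $\sum_{U<u\le2U}|\alpha_u|^2\ll\lambda^22^R$. Summing over the $O(\lambda)$ dyadic values of $U$ proves \eqref{meansq}.

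 The Cauchy--Schwarz inequality, \eqref{trivial}, \eqref{meansq} and \eqref{param} give
 \[
  \sum_{u>L^2}|\alpha_u|^2(2k)^{\omega(u)}\ll\Big(\lambda^32^R\cdot4^R\prod_{p\le M}\Big(1+\frac{4k^2}p\Big)\Big)^{1/2}\le2^{(3/2+o(1))R}.
 \]
 Put $\Sigma(n;y,\beta,\nu)=\sum_{u>L^2}\sleg un\alpha_u$ and $X=4P_2^2$. Keep the parameters fixed, expand $|\Sigma|^{2k}$ and sum over all odd $n\le X$. If $u_1\cdots u_{2k}$ is not a square, the sum over $n$ is a sum of a nonprincipal character modulo $4u_1\cdots u_{2k}$, hence it is at most $4M^{2k}$. These terms contribute $P_1^{O(k)}\le X$ in total. The other terms are bounded by \eqref{bonami}. Therefore
 \begin{equation}\label{moment}
  \sum_{n\le X,\ 2\nmid n}|\Sigma(n;y,\beta,\nu)|^{2k}\le X\,2^{(3/2+o(1))Rk}.
 \end{equation}
 The partial derivatives of $\Sigma$ in $y$ and $\beta$ are $O(2^RM^2)=O(P_1^9)$. So there is a set of at most $P_1^{22}$ triples $(y,\beta,\nu)$, independent of $n$, on which the maximum of $|\Sigma|$ is within $O(1)$ of its supremum over all the parameters. Our average involves $\gg X/\lambda^2$ values of $n$. By H\"older's inequality, \eqref{moment} and \eqref{param},
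 \[
  \E_n\sup_{y,\beta,\nu}|\Sigma(n;y,\beta,\nu)|\ll(\lambda^2P_1^{22})^{1/2k}\,2^{(3/4+o(1))R}=2^{(3/4+o(1))R}.
 \]
 This holds for each $d$, and it is much smaller than the right-hand side of \eqref{signal2}.

 \medskip

 Consequently $\E_{n,d}\sum_{u\le L^2}|\alpha_u|\ge2$, where the parameters take again their actual values. By \eqref{trivial} the inner sum never exceeds $L^2$. So it is at least $1$ for a proportion at least $L^{-2}$ of the pairs $(n,d)$, which we call \emph{good}.

 For a good pair there are $u\le L^2$ and $g\mid L$ such that, with $m=ndg$,
 \[
  \Big|\sum_{\substack{v\ge1\\\gcd(v,dg)=1}}e\Big(\frac{uv^2t}m\Big)\psi\Big(\frac{uv^2N}m\Big)\Big|\ge2^{-R}L^{-2}\sqrt{\frac mN}.
 \]
 Dropping the condition $\gcd(v,d)=1$ changes the sum by $O(P_1^{-1}\sqrt{m/N})$, which is negligible. We remove the condition $\gcd(v,g)=1$ by M\"obius inversion, which produces at most $2^R$ sums, and we remove $\psi$ by partial summation. In view of \eqref{sizeL}, we obtain an integer $h=uf^2\le L^4$ with $f\mid g$, and an integer $V\le\sqrt{m/N}$, such that
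 \[
  \Big|\sum_{1\le v\le V}e\Big(\frac{hv^2t}m\Big)\Big|\ge L^{-3}\sqrt{\frac mN}.
 \]
 The right-hand side is at least $L^{-3}V$ and, trivially, at most $V$. So \eqref{weyl} gives $1\le b_0\le L^{O(1)}$ with $\|b_0ht/m\|\le L^{O(1)}N/m$. Thus for each good pair there are integers $a$ and $b=b_0h$ with
 \begin{equation}\label{center}
  bt\equiv a\pmod{nd},\qquad1\le b\le L^{C_4},\qquad|a|\le L^{C_4}N,
 \end{equation}
 where $C_4$ is absolute.

 Fix $n$ such that $(n,d)$ is good for a proportion at least $L^{-2}$ of the values of $d$. If $(a,b)$ and $(a',b')$ correspond to two of these values, then $n\mid ab'-a'b$ and $|ab'-a'b|\le2L^{2C_4}N<n$. So all the fractions $a/b$ coincide. Write their common value in lowest terms. Since the denominators in \eqref{center} are less than $P_1$, we still have $bt\equiv a\pmod p$ for every $p$ in the set $\PP'$ of the primes dividing those $d$. Moreover $|\PP'|\gg|\PP_1|/L=P_1^{1-o(1)}$, and $b$ and $a$ have the sizes required in the statement.

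 \medskip

 For $j\in S$ with $bj+a\ne0$, write $bj+a=u_jy_j^2$ with $u_j$ squarefree, possibly negative. Put $z_p=\epsilon_p\sleg bp$ for $p\in\PP'$ and $z_p=0$ otherwise. If $p\in\PP'$ does not divide $bj+a$, then $z_p\sleg{u_j}p=\phi_p(j)=1$. Hence
 \[
  \sum_{P_1<p\le2P_1}z_p\leg{u_j}p\ge|\PP'|-O(\lambda)\ge P_1^{1-o(1)}.
 \]
 Distinct values of $u_j$ give distinct characters in $\XX_2$, with $D_\chi\le N^2$. Lemma~\ref{l_artin} with $X=N^2$, $P=P_1$ and $\eta=P_1^{-o(1)}$ shows that the $u_j$ take only $N^{o(1)}$ values. One of them is therefore shared by $N^{1/2-o(1)}$ elements of $S$, and $(b:a)$ is admissible for the set of these elements.
\end{proof}

\end{document}
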